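# The Eyring–Kramers law for mean-field interacting diffusions at fixed temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ reversible diffusions with mean-field or local mean-field interaction, possibly in a quenched random environment, whose free energy has several wells. At fixed temperature and as $N\to\infty$, we determine the mean transition time and the spectral gap up to a factor $1+o(1)$. We also prove that the transition time is asymptotically exponential from deterministic initial configurations. The interaction may have infinite rank and either sign, and minima and saddles may form manifolds. This solves a problem posed by Bashiri and Menz.

## 1. Introduction

Consider the system
$$dX^i=-\nabla V(a_i,X^i)\,dt-\frac1N\sum_{j=1}^N\nabla_xW(a_i,X^i;a_j,X^j)\,dt+\sqrt2\,d\mathsf B^i .\tag{1}$$
The frozen label $a_i$ records a spatial position and an environment. Without labels, (1) is the classical McKean–Vlasov particle system.

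Dawson and Gärtner [DG2] proved its path large deviation principle. Müller [Mü] extended this to local mean-field interactions in a random environment, with metastability as the stated motivation. The basic question is how long the system takes to pass between wells of its free energy $F$.

**Previous results.**

- Dawson and Gärtner [DG1] announced, without proof, that this time is $e^{ND+o(N)}$, where $D$ is the free energy barrier. Gvalani and Schlichting [GS] proved a mountain pass theorem and bounds on fixed time horizons. Banerjee [Ba] established the exponent $D$ for general smooth interactions on the circle.
- Monmarché [Mo1] obtained exponentially large, asymptotically exponential exit times for quadratic attraction. Chan-Ashing and Cormier [CC] proved exponential lower bounds without reversibility.
- Bashiri and Menz [BM] studied quadratic attraction on $\mathbb R$, started from a last-exit distribution. At fixed temperature they found the mean time up to a constant factor. They obtained the prefactor when, in addition, the temperature tends to zero and the interaction is strong. They left open the Eyring–Kramers formula at fixed temperature, and deterministic initial conditions.
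- Sharp prefactors are known for finite-dimensional diffusions [BEGK] and for gradient SPDEs with small noise [BG, BD]. They are also known for a particle model whose empirical mean is itself a diffusion [Mo2], and for some discrete mean-field models, notably the random field Curie–Weiss model [BBI].

**What is new.** In the simplest case (no labels, one minimum $p_0$, one saddle $p_1$) we prove
$$\mathbf E[\tau]=(1+o(1))\,\frac{2\pi}{\lambda}\sqrt{\frac{|\det Q_{p_1}|}{\det Q_{p_0}}}\;e^{N(F(p_1)-F(p_0))}.\tag{2}$$
Here $Q_p$ is the Hessian of $F$, the determinants are Fredholm determinants, and $\lambda$ is the unstable eigenvalue of the McKean–Vlasov equation linearised at $p_1$.

The general theorem includes quenched disorder. It also includes manifolds of critical points, which continuous symmetries produce, and there it gives a formula of the type predicted by Langer [La]. We do not treat non-gradient drifts or singular interactions.

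The difficulty is that the dimension grows while the noise on each particle stays of order one, and in general no finite-dimensional order parameter is Markov. The proof rests on three steps.

1. A bounded function of small Dirichlet energy is exponentially close to one constant under all regular product measures in a well (Section 5).
2. Moving every particle along one vector field crosses the saddle with sharp control of the energy. The derivative of $F$ along that field is an asymptotically optimal reaction coordinate (Section 7).
3. The exponential precision in the first step lets us pass to individual initial configurations (Section 8).

The error-function test function and the restriction to one-dimensional fibres come from [BEGK]. The Laplace asymptotics follow Bolthausen [Bo]. The use of a resolvent equation is in the spirit of [LMS].

## 2. Setting and results

### The model

Labels lie in a compact metric space $\Lambda$ and may depend on $N$. We assume that $\alpha_N=N^{-1}\sum_i\delta_{a_i}$ converges weakly to some $\alpha$. Particles move on $M$, which is $\mathbb R^d$ or a closed connected Riemannian manifold. For $z=(a,x)$ we assume
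$$W(z,z')=\langle\phi(z),S\phi(z')\rangle,$$
where $\phi$ takes values in a separable Hilbert space $\mathcal H$ and $S$ is bounded and self-adjoint. The functions $V,\phi$ and all their $x$-derivatives are jointly continuous. If $M=\mathbb R^d$, we also assume that $\nabla\phi$, $\nabla^2\phi$ and $\nabla_x^2W$ are bounded, and that for some $c,C,\kappa>0$,
$$c|x|^\kappa-C\le\nabla^2V\le C(1+|x|^\kappa).$$

Every smooth symmetric kernel on a closed manifold has this form. Indeed, expand $W=\sum W_{kl}\,e_k\otimes e_l$ in Laplace eigenfunctions, put $c_k=\sup_l|W_{kl}|^{1/4}$, and take $\phi=(c_ke_k)_k$ and $S_{kl}=W_{kl}/(c_kc_l)$, with $0/0=0$. Müller's model $W=-J(a,a')xx'$, with smooth symmetric $J$ and a confining polynomial of degree at least four, is therefore covered too.

Let $\mathcal P$ be the $2$-Wasserstein space over $\Lambda\times M$. Write $L_N(x)=N^{-1}\sum_i\delta_{(a_i,x_i)}$ and $m(\nu)=\nu(\phi)$. The process (1) is reversible for $e^{-H_N}dx$, where
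$$H_N=NL_N(V)+\tfrac N2\langle m(L_N),Sm(L_N)\rangle .$$
The free energy of $\nu=\alpha(da)\rho_a(x)dx$ is
$$F(\nu)=\nu(\log\rho+V)+\tfrac12\langle m(\nu),Sm(\nu)\rangle,$$
and $F=\infty$ at all other points of $\mathcal P$.

### Critical points

For $p\in\mathcal H$ put
$$V_p=V+\langle Sp,\phi\rangle,\qquad \mu_{p,a}=\frac{e^{-V_p(a,x)}dx}{\mathsf z(a,p)},\qquad\mu_p=\alpha(da)\mu_{p,a},$$
where $\mathsf z$ is the normalising constant. A measure $\nu$ is *critical* if $\nu=\mu_{m(\nu)}$, and we then identify it with $p=m(\nu)$.

At a critical point, let $\mathcal X_p\subset L^2(\mu_p)$ be the space of functions with mean zero given the label. On $\mathcal X_p$ define
$$B_pg=\mu_p(g\phi),\qquad Q_p=I+B_p^*SB_p,\qquad A_p=-\Delta+\nabla V_p\cdot\nabla .$$
The operator $Q_p-I$ is trace class. It is the integral operator with kernel $W$, compressed to $\mathcal X_p$. Let $\Pi_p$ be the orthogonal projection onto $\ker Q_p$. The *index* of $p$ is the number of negative eigenvalues of $Q_p$.

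The linearised McKean–Vlasov equation is $\dot g=-A_pQ_pg$. At a point of index one, $-A_pQ_p$ has a unique positive eigenvalue $\lambda(p)$ (Lemma 7).

A *nondegenerate manifold* is a smooth compact submanifold $\Sigma\subset\mathcal H$ without boundary, consisting of critical points, such that $\dim\ker Q_p=\dim T_p\Sigma=:k(p)$. Its components may have different dimensions, including zero. It carries the Fisher metric $|t|_p=\|B_p^*St\|$, with volume measure $\mathrm{vol}$.

The following quantities account for the actual labels:
$$G_N(p)=-\tfrac12\langle p,Sp\rangle-\int\log\mathsf z(a,p)\,\alpha_N(da),\qquad b_N(p)=\int\mu_{p,a}(\phi)\,(\alpha_N-\alpha)(da),$$
$$F_N(p)=G_N(p)+\tfrac12\langle b_N,Sb_N\rangle-\tfrac12\big\langle B_p^*Sb_N,(Q_p+\Pi_p)^{-1}B_p^*Sb_N\big\rangle .$$
We have $F_N\to F$ uniformly on $\Sigma$, and $F_N=F$ if there are no labels. Define a measure on $\Sigma$ by
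$$Z_N(dp)=\Big(\frac N{2\pi}\Big)^{k(p)/2}\frac{e^{-NF_N(p)}}{\sqrt{|\det(Q_p+\Pi_p)|}}\,\mathrm{vol}(dp).$$

### Wells

A *well at level $h$* is a path component of $\{F<h\}$. Fix such a well $\mathcal W$.

- Its *bottom* $\Sigma_0$ is the set where $F|_{\mathcal W}$ attains its minimum $F_0$.
- Its *depth* is $D=h-F_0$.
- Its *gate* is $\Sigma_1=K_0\cap K_1$, where $K_0=\overline{\mathcal W}$ and $K_1=\overline{\{F\le h\}\setminus K_0}$.

Another well at level $h$ is *adjacent* if its closure meets $\Sigma_1$. Both $\Sigma_0$ and $\Sigma_1$ consist of critical points (Section 4).

For an open set $O\subset\mathcal P$ let $\tau_O=\inf\{t\ge0:L_N(X_t)\in O\}$. Fix an open target $\mathcal U$ with $\overline{\mathcal U}\cap K_0=\emptyset$. Our hypotheses are as follows.

**(H1)** $\Sigma_0$ and $\Sigma_1$ are nondegenerate manifolds, and $\Sigma_1$ is nonempty and of index one.

**(H2)** Every adjacent well meets $\mathcal U$.

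**(H3)** There is $\gamma\in(0,D)$ such that, for each local minimiser $q$ of $F$ with $F(q)<\infty$, the well of $q$ at level $F(q)+\gamma$ meets $\Sigma_0\cup\mathcal U$.

**(H4)** $b_N=O(N^{-1/2})$ uniformly on $\Sigma_0\cup\Sigma_1$.

Hypothesis (H3) excludes other traps that are as deep as $\mathcal W$. Hypothesis (H4) is void without labels. Put
$$\mathrm{Cap}_N=\frac1{2\pi}\int_{\Sigma_1}\lambda\,dZ_N,\qquad\theta_N=\frac{Z_N(\Sigma_0)}{\mathrm{Cap}_N}.$$
We write $x^N\to\nu$ if $L_N(x^N)\to\nu$, and $\nu_t$ for the McKean–Vlasov solution started at $\nu$.

**Theorem 1.** *Assume (H1)–(H4). Let $x^N\to\nu$, where $\nu\in\mathcal W$, or more generally where $(\nu_t)$ enters $\mathcal W$ before meeting $\overline{\mathcal U}$. Then under $\mathbf P_{x^N}$ the variable $\tau_{\mathcal U}/\theta_N$ converges in law, and with all moments, to an exponential variable of mean one. In particular,*
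$$\mathbf E_{x^N}[\tau_{\mathcal U}]=(1+o(1))\,\theta_N .$$

**Theorem 2.** *Assume (H1) and (H4). Suppose that the minimum $F_*$ of $F$ outside $\mathcal W$ satisfies $F_*\le F_0$, and that it is attained exactly on a connected nondegenerate manifold $\Sigma_*$ on which $b_N=O(N^{-1/2})$. Suppose that (H2) and (H3) hold for every small neighbourhood $\mathcal U$ of $\Sigma_*$. Then the spectral gap of (1) satisfies*
$$\mathrm{gap}_N=(1+o(1))\,\mathrm{Cap}_N\Big(\frac1{Z_N(\Sigma_0)}+\frac1{Z_N(\Sigma_*)}\Big).$$

Without labels, and for manifolds of dimensions $k_0$ and $k_1$, we have $\theta_N=CN^{(k_0-k_1)/2}e^{ND}$ with an explicit $C$. For two single points this is (2).

The landscape hypotheses hold generically. Call $F$ *Morse* if $\ker Q_p=0$ at every critical point.

**Corollary 3.** *For a residual set of $k\in\mathcal H$, replacing $V$ by $V+\langle k,\phi\rangle$ makes $F$ Morse.*

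*Let $F$ be Morse, and let $p_0$ be a local minimiser that is not the unique global minimiser. Let $h$ be the infimum of the levels at which $p_0$ shares a well with another local minimiser $q$ satisfying $F(q)\le F(p_0)$. Then (H1)–(H3) hold for the well $\mathcal W$ of $p_0$ at level $h$ and any small neighbourhood $\mathcal U$ of the local minimisers outside $\mathcal W$. If there are exactly two local minimisers, the landscape hypotheses of Theorem 2 hold too.*

Here is a case in which every hypothesis can be checked. Let the labels be the points of a regular lattice in the unit torus $\mathbb T^d$. Let $M=\mathbb R$, let $V$ be a confining even quartic polynomial, and let $W=-J(a-a')xx'$ with $J$ smooth and even. Write $\mathsf m(t)$ for the mean of the law proportional to $e^{-V(x)+tx}dx$, and put $\chi_0=\mathsf m'(0)$.

**Corollary 4.** *Suppose that $\chi_0\hat J(0)>1>\chi_0\hat J(k)$ for all $k\ne0$. Let $u_*$ be the positive solution of $u=\mathsf m(\hat J(0)u)$, and put $\chi_*=\mathsf m'(\hat J(0)u_*)$. Then the time $\tau$ to go from the phase with magnetisation $-u_*$ to a small neighbourhood of the phase $+u_*$ is asymptotically exponential, and*
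$$\mathbf E[\tau]\sim\frac2{\mathrm{gap}_N}\sim\frac{2\pi}\lambda\prod_{k\in\mathbb Z^d}\sqrt{\frac{|1-\chi_0\hat J(k)|}{1-\chi_*\hat J(k)}}\;e^{ND}.$$
*Here $D$ is the difference of free energies between the constant profiles $0$ and $u_*$. The number $\lambda>0$ solves*
$$\hat J(0)\,\langle x,A(A+\lambda)^{-1}x\rangle=1,\tag{3}$$
*where $A=-\partial_x^2+V'\partial_x$ acts in $L^2$ of the probability measure proportional to $e^{-V}dx$.*

Constant $J$ gives the quartic model of [BM] at every subcritical temperature. The lower bound in [BM, Theorem II] has the same form, with $\lambda$ replaced by $\hat J(0)-1/\chi_0$. The spectral measure of $x$ has mass $\chi_0$ and first moment $1$, and it is not a point mass. Jensen's inequality in (3) therefore gives $\lambda<\hat J(0)-1/\chi_0$. So the magnetisation alone predicts a strictly smaller prefactor than the true one.

**Random environments.** The theorems hold for all deterministic arrays of labels. They therefore hold in probability for random labels, provided that $\alpha_N\to\alpha$ in probability and $\sqrt N\sup|b_N|$ is tight. This covers lattice positions carrying i.i.d. environments, with $V$ and $\phi$ smooth in the position. In that case Riemann sums converge faster than any power of $N$, and tightness follows from a second moment bound and the Sobolev embedding on the critical manifolds.

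## 3. Preliminaries

We use the following conventions.

- $\mathcal C^r$ is the open $r$-neighbourhood of $\mathcal C\subset\mathcal P$, and $\int_{\mathcal C}\cdots dx$ is the integral over $\{x:L_N(x)\in\mathcal C\}$.
- Functions on $\mathcal P$ are regarded as functions of $x$ through $L_N$. A Lipschitz function on $\mathcal P$ then has gradient $O(N^{-1/2})$.
- $\mathcal E(u)=\int|\nabla u|^2e^{-H_N}dx$.
- A sequence $s_N$ is *exponentially small* if $\limsup N^{-1}\log|s_N|<0$.
- All statements about sequences also apply along subsequences of $N$.

A *regular* kernel is a probability kernel $\nu_a=e^{\ell(a,x)-V(a,x)}dx$ with $\ell$ continuous, and Lipschitz in $x$ uniformly in $a$. We regard it as the point $\alpha(da)\nu_a$ of $\mathcal P$, and put $\mathbb P_\nu=\bigotimes_i\nu_{a_i}$ and $\mathbb P_p=\mathbb P_{\mu_p}$. We write $\nu_N\Rightarrow\nu$ if $\ell_N\to\ell$ locally uniformly with a common Lipschitz constant.

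Mixtures of regular kernels are regular. By truncating and mollifying its density, every $\omega$ with $F(\omega)<\infty$ is a limit of regular $\omega_n$ with $F(\omega_n)\to F(\omega)$.

Let $G$ denote $G_N$ with $\alpha$ in place of $\alpha_N$. Expanding the quadratic term gives, for every $p\in\mathcal H$,
$$e^{-H_N}dx=e^{-NG_N(p)}e^{-\frac12\langle Y,SY\rangle}\,\mathbb P_p(dx),\qquad Y=\sqrt N\,(m(L_N)-p),\tag{4}$$
$$F(\nu)=G(p)+\mathrm{Ent}(\nu|\mu_p)+\tfrac12\langle m(\nu)-p,S(m(\nu)-p)\rangle,\tag{5}$$
the second identity for $\nu$ with label marginal $\alpha$. Convexity of entropy gives, with $y=m(\omega)-m(\nu)$,
$$F((1-t)\nu+t\omega)\le(1-t)F(\nu)+tF(\omega)-\tfrac12t(1-t)\langle y,Sy\rangle.\tag{6}$$

We use five standard facts.

**(F1)** $F$ has compact sublevel sets, and $\limsup N^{-1}\log\int_{\mathcal C}e^{-H_N}dx\le-\inf_{\mathcal C}F$ for closed $\mathcal C$. If $\nu_N\Rightarrow\nu$, then $\mathbb P_{\nu_N}(\mathrm{dist}(L_N,\nu)>r)$ is exponentially small for every $r>0$.

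This is Sanov's theorem for independent, non-identically distributed variables [DG2, Theorem 3.5], together with Varadhan's lemma. The superquadratic growth of $V$ gives exponential tightness in $\mathcal P$. Varying kernels are covered because $\|d\mathbb P_{\nu_N}/d\mathbb P_\nu\|_{L^2}=e^{o(N)}$.

**(F2)** Regular kernels satisfy logarithmic Sobolev and Poincaré inequalities, with constants controlled by the Lipschitz constant of $\ell$ [AS]. The same constants hold for their products.

**(F3)** If $x^N\to\nu$, then $L_N(X_t)\to\nu_t$ in probability, uniformly on bounded time intervals. This follows by synchronous coupling [Sz], since the drift is one-sided Lipschitz.

**(F4)** If $\nu$ has label marginal $\alpha$, then $F(\nu_t)$ is nonincreasing and is finite for $t>0$. Its dissipation is the Fisher information of $\nu_t$ relative to $\mu_{m(\nu_t)}$. This is the entropy identity for the Fokker–Planck equation, integrated over labels; see [AGS, BB]. By (F2) and compactness, $(\nu_t)$ therefore has a critical accumulation point.

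**(F5)** If $M=\mathbb R^d$, then $\sup_{N,x}\mathbf E_x[N^{-1}\sum_i|X^i_1|^4]<\infty$, because Itô's formula gives $y'\le C-cy^{1+\kappa/4}$ for this moment. For fixed $N$ and either choice of $M$, the semigroup is ultracontractive [RW]. So the spectrum is discrete and eigenfunctions are bounded.

## 4. Wells and saddles

**Lemma 5.** *Suppose that $F(\omega)<h$, or that $F(\omega)=h$ and $\omega$ is not critical. Then there are a neighbourhood $O$ of $\omega$ and a well $\mathcal W'$ at level $h$ such that every $\nu\in O\cap\{F\le h\}$ starts a path lying in $\mathcal W'$ at all positive times.*

*Proof.* In the first case, use the segment from $\nu$ to $\omega$ and (6).

In the second case, put $\omega'=\mu_{m(\omega)}$ and $e=\mathrm{Ent}(\omega|\omega')>0$. By (5) and (6), for $\nu$ near $\omega$ with $F(\nu)\le h$,
$$F((1-t)\nu+t\omega')\le h-te/2+Ct^2 .$$
This is less than $h$ on some interval $(0,t_0]$. By the first case, the endpoints at $t_0$ lie in one well if $O$ is small. ∎

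The lemma holds at every level. It has three consequences.

- Wells are relatively open and closed in $\{F<h\}$.
- Each well contains a minimiser of $F$ over that well. This point is a local minimiser, and local minimisers are critical.
- If $\omega\in K_0$ is as in the lemma, then $\mathcal W'=\mathcal W$ and so $\omega\notin K_1$. Hence $\Sigma_1$ consists of critical points with $F=h$.

### Transport

Let $\mathcal D$ be the space of finite sums of functions $b(a)u(x)$, with $b\in C(\Lambda)$ and $u\in C_c^\infty(M)$. A *field* is $v=\nabla u$ with $u\in\mathcal D$. Its flow $T_t$ fixes labels, and acts on measures and on configurations. Define
$$\Xi_v(\nu)=\nu(v\cdot\nabla V-\operatorname{div}v)+\langle Sm(\nu),\nu(v\cdot\nabla\phi)\rangle,\qquad\Xi_v'(\nu)=\frac d{dt}\Big|_{t=0}\Xi_v(T_t\nu).$$
Both functions are continuous on $\mathcal P$. By change of variables,
$$\frac d{dt}F(T_t\nu)=\Xi_v(T_t\nu),\qquad\frac d{dt}\big[H_N(T_tx)-\log\operatorname{Jac}T_t(x)\big]=N\,\Xi_v(T_tL_N(x)),\tag{7}$$
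the first identity when $F(\nu)<\infty$.

At a critical point $p$, put $g_v=v\cdot\nabla V_p-\operatorname{div}v\in\mathcal X_p$. Then $\mu_p(v\cdot\nabla f)=\mu_p(g_vf)$ for smooth $f$, and
$$\Xi_v(\nu)=\nu(g_v)+\langle S(m(\nu)-p),\nu(v\cdot\nabla\phi)\rangle.\tag{8}$$
Hence $\Xi_v(p)=0$. If $T'$ is the flow of a second field $v'$, then
$$\frac d{dt}\Big|_{t=0}\Xi_v(T'_t\mu_p)=\langle g_v,Q_pg_{v'}\rangle.\tag{9}$$
In particular $\Xi_v'(p)=\langle g_v,Q_pg_v\rangle$.

Finally, the function $\xi_v=\sqrt N\,\Xi_v(L_N)$ satisfies $|\nabla\xi_v|^2=\Upsilon_v(L_N)$, where
$$\Upsilon_v(\nu)=\nu\Big(\big|\nabla\big[v\cdot\nabla V_{m(\nu)}-\operatorname{div}v+\langle S\nu(v\cdot\nabla\phi),\phi\rangle\big]\big|^2\Big).$$
The function $\Upsilon_v$ is continuous, and $\Upsilon_v(p)=\mu_p(|\nabla Q_pg_v|^2)$.

**Lemma 6.** *Let $p\in\Sigma_1$ and $\Xi'_v(p)<0$. After replacing $v$ by $-v$ if necessary, there are an open set $O\ni p$, a number $\delta>0$ and an adjacent well $\mathcal W'$ such that, for $\nu\in O\cap\{F\le h\}$ and $0<t\le\delta$,*
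$$\Xi_v(\nu)\ge0\ \Longrightarrow\ T_{-t}\nu\in\mathcal W,\qquad\Xi_v(\nu)\le0\ \Longrightarrow\ T_t\nu\in\mathcal W'.$$
*We then call $v$ oriented on $O$. In this case $\Xi_v>0$ on $O\cap K_0\setminus\Sigma_1$, and $\Xi_v<0$ on $O\cap K_1\setminus\Sigma_1$. If $v'$ is oriented on $O'$, then $\langle g_v,Q_qg_{v'}\rangle\le0$ at every $q\in\Sigma_1\cap O\cap O'$.*

*Proof.* For small $O$ and $\delta$, the function $t\mapsto F(T_t\nu)$ is strictly concave on $[-\delta,\delta]$. If $\Xi_v(\nu)\le0$, it is less than $h$ on $(0,\delta]$. After shrinking $O$, Lemma 5 shows that $T_\delta\nu$ lies in the well $\mathcal W_+$ of $T_\delta\mu_p$. The case $\Xi_v(\nu)\ge0$ gives a well $\mathcal W_-$ in the same way.

Since $O$ meets $\mathcal W$, one of $\mathcal W_\pm$ equals $\mathcal W$. Since $O$ meets $\{F\le h\}\setminus K_0$, they do not both equal $\mathcal W$. This proves the two implications.

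They force $\Xi_v>0$ on $O\cap\mathcal W$, and $\Xi_v<0$ on $O\cap\{F\le h\}\setminus K_0$. By continuity, the weak inequalities hold on $O\cap K_0$ and $O\cap K_1$. A zero of $\Xi_v$ in $O\cap\{F\le h\}$ belongs to $\overline{\mathcal W}\cap\overline{\mathcal W'}\subset\Sigma_1$, which gives the strict inequalities.

The last claim follows from (9), because $\Xi_v(T'_{-t}\mu_q)>0$ for small $t>0$. ∎

### The unstable eigenvalue

For each label, all powers of $-\Delta+\nabla V_p\cdot\nabla$ are essentially self-adjoint on $C_c^\infty(M)$ [Ch]. So $(1+A_p^2)\mathcal D$ is dense in $L^2(\mu_p)$. Thus $\mathcal D$ is a core for $A_p^2$, and hence for $A_p^{3/2}$ and $A_p$. Since $g_{\nabla u}=A_pu$, the functions $g_v$ are dense in $\mathcal X_p$. In particular $Q_p\ge0$ at local minimisers.

A form of index one satisfies the reverse Cauchy–Schwarz inequality
$$\langle g,Qg'\rangle^2\ge\langle g,Qg\rangle\langle g',Qg'\rangle\qquad\text{whenever }\langle g,Qg\rangle<0.\tag{10}$$

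**Lemma 7.** *At a critical point of index one, $-A_pQ_p$ has exactly one positive eigenvalue, and*
$$\lambda(p)=\sup_v\frac{-\Xi'_v(p)}{\mu_p(|v|^2)}=\inf_v\frac{\Upsilon_v(p)}{-\Xi_v'(p)},$$
*where $v$ ranges over fields with $\Xi'_v(p)<0$. One sequence of fields optimises both expressions. The function $\lambda$ is continuous on $\Sigma_1$.*

*Proof.* We omit $p$. By (F2), $A^{-1}$ is bounded on $\mathcal X$. For $s\ge0$, the essential spectrum of $Q+sA^{-1}$ lies in $[1,\infty)$. The bottom of its spectrum is continuous in $s$ and negative at $s=0$.

It is positive for large $s$. Otherwise there would be unit vectors with $\langle g_n,(Q+nA^{-1})g_n\rangle\le\frac12$. Then $A^{-1/2}g_n\to0$, so $g_n\to0$ weakly and $\langle g_n,Qg_n\rangle\to1$, a contradiction. Hence $Q+\lambda A^{-1}$ has a kernel for some $\lambda>0$, and this $\lambda$ is an eigenvalue of $-AQ$.

Take any eigenpair $(\lambda,g_*)$ with $\lambda>0$, and put $u_*=A^{-1}g_*$. Then $Qg_*=-\lambda u_*$. Normalise so that $\langle g_*,Qg_*\rangle=-1$, that is, $\mu(|\nabla u_*|^2)=1/\lambda$. For every field $v$,
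$$\langle g_v,Qg_*\rangle=-\lambda\,\mu(v\cdot\nabla u_*)=\mu(\nabla Qg_v\cdot\nabla u_*).$$
By (10) and Cauchy–Schwarz, $-\Xi'_v\le\lambda\,\mu(|v|^2)$ and $-\Xi_v'\le\Upsilon_v/\lambda$.

The function $(Q-I)g_*$ is Lipschitz in $x$. So $g_*=-\lambda u_*-(Q-I)g_*$ lies in the domain of $A^{1/2}$, and $u_*$ lies in that of $A^{3/2}$. Approximate $u_*$ in this graph norm by $u_n\in\mathcal D$. For $v=\nabla u_n$ we get $\Xi'_v\to-1$, $\mu(|v|^2)\to1/\lambda$ and $\Upsilon_v\to\lambda$. This proves both formulas, and with them uniqueness. The first formula makes $\lambda$ lower semicontinuous, and the second makes it upper semicontinuous. ∎

## 5. Functions of small energy are constant on wells

**Lemma 8.** *Let $|u_N|\le1$ and $\mathcal E(u_N)\le e^{-Nh'+o(N)}$. For each well $\mathcal W'$ at level $h'$ there are numbers $c_N(\mathcal W')\in[-1,1]$ such that $\mathbb E_{\nu_N}(u_N-c_N(\mathcal W'))^2$ is exponentially small whenever $\nu_N\Rightarrow\nu\in\mathcal W'$.*

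*Proof. Variances.* The density of $\mathbb P_{\nu_N}$ with respect to $e^{-H_N}dx$ is
$$\exp N\big(L_N(\ell_N)+\tfrac12\langle m(L_N),Sm(L_N)\rangle\big).$$
Now $\nu(\ell)+\frac12\langle m(\nu),Sm(\nu)\rangle=F(\nu)<h'$. So for some $c>0$ and all large $N$, this density is at most $e^{N(h'-c)}$ when $L_N$ lies in a small ball around $\nu$. Let $\eta$ be a Lipschitz cutoff supported in this ball and equal to $1$ near $\nu$. The Poincaré inequality (F2), applied to $\eta u_N$, gives
$$\operatorname{Var}_{\nu_N}(u_N)\le Ce^{N(h'-c)}\mathcal E(u_N)+C\,\mathbb P_{\nu_N}(\eta\ne1).$$
Both terms are exponentially small.

*Means along a segment.* Let $\nu_N\Rightarrow\nu$ and $\nu_N'\Rightarrow\nu'$, and suppose that the segment $[\nu,\nu']$ lies in $\mathcal W'$. Put $\nu_N^t=(1-t)\nu_N+t\nu_N'$. The scores $(\nu_N'-\nu_N)/\nu_N^t$ are centred and are bounded by $e^{C(1+|x|)}$, so their variances are uniformly bounded. Therefore
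$$\Big|\frac d{dt}\mathbb E_{\nu_N^t}u_N\Big|\le C\sqrt N\,\operatorname{Var}_{\nu_N^t}(u_N)^{1/2}.$$
The first step applies along every convergent sequence $t_N$. So the right side is exponentially small uniformly in $t$, and the means at the two endpoints differ by an exponentially small amount.

*Connectivity.* For $\omega\in\mathcal W'$, choose a regular $\omega'$ and a neighbourhood $O_\omega$ of $\omega$ such that
$$F(\omega')+\tfrac12\|S\|\,|m(\nu)-m(\omega')|^2<h'\qquad\text{for }\nu\in O_\omega.$$
By (6), every regular point of $O_\omega\cap\mathcal W'$ is joined to $\omega'$ by a segment in $\mathcal W'$. Cover a path in $\mathcal W'$ by a finite chain of sets $O_\omega$, and choose a regular point of $\mathcal W'$ in each overlap. This joins any two regular points of $\mathcal W'$ by finitely many segments with regular endpoints. We may thus take $c_N(\mathcal W')$ to be the mean of $u_N$ at one fixed regular point. ∎

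We record two consequences.

First, suppose that $u_N=1$ on an open subset of $\mathcal P$ that meets $\mathcal W'$. This set contains a regular point of $\mathcal W'$, so $c_N(\mathcal W')\to1$ by (F1).

Second, let $\Sigma\subset\mathcal W'$ be $\Sigma_0$ or $\Sigma_*$. Then for small $r$,
$$e^{NF(\Sigma)}\int_{\Sigma^r}(u_N-c_N(\mathcal W'))^2e^{-H_N}dx\quad\text{is exponentially small.}\tag{11}$$
Indeed, by (4), on a small enough ball around $p\in\Sigma$ we have $e^{-H_N}dx\le e^{-NF(\Sigma)+\varepsilon N}\mathbb P_p$. Choose $\varepsilon$ below the exponential rate that Lemma 8 gives at $p$. Finitely many such balls cover $\Sigma$, and (F1) handles the rest of $\Sigma^r$.

## 6. Laplace asymptotics

**Lemma 9.** *Let $\mathsf Z_N=N^{-1/2}\sum_{i\le N}\Psi_{N,i}$, where the summands are independent centred vectors in a separable Hilbert space with $\mathbb Ee^{|\Psi_{N,i}|}\le C_0$. Suppose that the covariance of $\mathsf Z_N$ converges in trace norm to $\Gamma$. Let $\Theta$ be self-adjoint, with $\|\Theta\|\le C_0$ and $\Gamma^{1/2}\Theta\Gamma^{1/2}\le1-1/C_0$. Then there is $\varepsilon>0$, depending only on $C_0$, such that*
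$$\limsup_N\mathbb E\big[e^{\frac12\langle\mathsf Z_N,\Theta\mathsf Z_N\rangle+\varepsilon|\mathsf Z_N|^2};\ |\mathsf Z_N|\le\varepsilon\sqrt N\big]<\infty .$$

*Proof.* For small $s=s(C_0)$ we have $\Theta+2s\le(\Gamma+s)^{-1}$. The limiting covariance of $\mathsf Z'=(\Gamma+s)^{-1/2}\mathsf Z_N$ has norm at most some $\varsigma=\varsigma(C_0)<1$. It suffices to bound $\mathbb E[e^{|\mathsf Z'|^2/2};|\mathsf Z'|\le\varepsilon'\sqrt N]$ for some $\varepsilon'=\varepsilon'(C_0)$.

Fix a small $\delta$. Choose a finite-rank orthogonal projection $P$ with $\mathbb E|(1-P)\mathsf Z'|^2\le\delta^3$ for large $N$. Choose finitely many unit vectors $e$ in its range such that $\max_e\langle e,y\rangle\ge(1-\delta)|y|$ there. If $|\mathsf Z'|>t$, then either $|(1-P)\mathsf Z'|>\delta t$, or $\langle e,\mathsf Z'\rangle>(1-\delta)^2t$ for some $e$.

We use Bernstein's inequality in Hilbert space [PS]. If independent centred vectors satisfy $\sum_i\mathbb E|\psi_i|^k\le\frac12k!\,b^2L^{k-2}$ for all $k\ge2$, then $\mathbb P(|\sum_i\psi_i|\ge t)\le2e^{-t^2/(2b^2+2Lt)}$. For $t\le\varepsilon'(C_0,\delta)\sqrt N$ this gives
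$$\mathbb P(|\mathsf Z'|>t)\le2e^{-t^2/(4\delta)}+C\exp\Big(-\frac{(1-\delta)^4t^2}{2(\varsigma+2\delta)}\Big).$$
For small $\delta=\delta(C_0)$, the right side is at most $C'e^{-(1+\delta)t^2/2}$. Integrating this tail bound finishes the proof. ∎

**Proposition 10.** *Let $\Sigma$ be a nondegenerate manifold on which $b_N=O(N^{-1/2})$, and let $w$ be bounded and continuous on $\mathcal P$. Consider either of the following cases.*

*(a) $Q_p\ge0$ on $\Sigma$. Put $\Xi=0$ and $\sigma=1$.*

*(b) $\Sigma$ has index one, and $\Xi=\sum_j\eta_j\Xi_{v_j}$ is a finite sum with continuous coefficients $\eta_j$. Put $g=\sum_j\eta_j(p)g_{v_j}$ and $\sigma(p)=-\langle g,Q_pg\rangle$, and assume that $\sigma>1/2$ on $\Sigma\cap\operatorname{supp}w$.*

*Then for all small $r$,*
$$\int_{\Sigma^r}w\,e^{-H_N-N\Xi^2}dx=\int_\Sigma\frac{w}{\sqrt{2\sigma-1}}\,dZ_N+o(Z_N(\Sigma)).$$
*Moreover, let $\varrho_N$ be uniformly bounded functions that tend to $0$ in $\mathbb P_{p_N}$-probability whenever $\Sigma\ni p_N\to p\in\operatorname{supp}w$. If the integrand on the left is multiplied by $\varrho_N$, the integral is $o(Z_N(\Sigma))$.*

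*Proof.* We may assume that $\Sigma$ is connected, of dimension $k$. In case (a) put $g=0$. We often omit the subscript $p$.

*Step 1: localisation along $\Sigma$.* Differentiating $p=m(\mu_p)$ gives $t=-BB^*St$ for $t\in T_p\Sigma$. Hence $t\mapsto-B^*St$ is an isometry of $T_p\Sigma$ onto $\ker Q$. Put $R_p=-\Pi B^*S$, so that $R_pB=\Pi$. In a local orthonormal frame $(t_l)$ of $T\Sigma$ we have $\|R_py\|^2=\sum_l\langle St_l(p),y\rangle^2$. For small $\rho$ define
$$I_N(y)=\Big(\frac N{2\pi}\Big)^{k/2}\int_{\Sigma\cap\{|p-y|<\rho\}}e^{-\frac N2\|R_p(y-p)\|^2}\,\mathrm{vol}(dp).$$

If $y\in\Sigma$, the map $p\mapsto(\langle St_l(p),y-p\rangle)_l$ vanishes at $y$, and its differential there is an isometry. By the inverse function theorem, this map can be used as a coordinate for all $y$ close to $\Sigma$. It follows that $\frac12\le I_N\le2$ near $\Sigma$ for large $N$, and that $I_N(y_N)\to1$ if $\mathrm{dist}(y_N,\Sigma)\to0$.

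Write $m=m(L_N)$. Inserting $I_N(m)/I_N(m)$ and using (4), the integral in the proposition becomes
$$\Big(\frac N{2\pi}\Big)^{k/2}\int_\Sigma e^{-NG_N(p)}\,\mathbb E_p\Big[\frac{w\,\mathbf 1_{\Omega_p}}{I_N(m)}\,e^{-\frac12\langle Y,SY\rangle-\frac12\|R_pY\|^2-N\Xi^2}\Big]\mathrm{vol}(dp),\tag{12}$$
where $\Omega_p=\{L_N\in\Sigma^r,\ |m-p|<\rho\}$. On $\Omega_p$, the measure $L_N$ is as close to $\mu_p$ as we wish, provided $\rho$ and $r$ are small. In particular, only points $p$ in a compact set on which $\sigma>1/2$ contribute.

*Step 2: Gaussian approximation.* Put $\beta=\sqrt N\,b_N(p)$, which is bounded. Under $\mathbb P_p$, the vector
$$\mathsf Z=\big(Y-\beta,\ (\sqrt N\,L_N(g_{v_j}))_j\big)$$
is a normalised sum of independent centred vectors. Along any sequence $p_N\to p$, its covariance converges in trace norm. By the central limit theorem, it converges in law to $(B\zeta,(\zeta(g_{v_j}))_j)$, where $\zeta$ is white noise on $\mathcal X_p$.

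By (8), $\sqrt N\,\Xi$ differs from
$$\sum_j\eta_j(p)\big[\sqrt N\,L_N(g_{v_j})+\langle SY,Bg_{v_j}\rangle\big]$$
by at most $\delta(1+|\mathsf Z|)$, where $\delta\to0$ as $L_N\to\mu_p$. After this replacement, the exponent in (12) is $\frac12\langle\mathsf Z,\Theta\mathsf Z\rangle+O(1+|\mathsf Z|)$ for a bounded operator $\Theta$. The condition of Lemma 9 for this $\Theta$ is the strict positivity of
$$\widehat Q=Q+\Pi+2\,Qg\otimes Qg .$$

In case (a) this is clear. In case (b), $\det\widehat Q=(1-2\sigma)\det(Q+\Pi)>0$. Also $\widehat Q\ge Q+\Pi$, so $\widehat Q$ has at most one nonpositive eigenvalue. Hence $\widehat Q>0$, uniformly in $p$ by compactness.

For small $\rho$ and $r$, Lemma 9 now shows that the integrand in (12) is uniformly integrable. This proves the assertion about $\varrho_N$. It also shows that, uniformly in $p$, the expectation in (12) is $o(1)$ plus $w(p)$ times
$$\mathbb E\exp\Big(-\tfrac12\langle\beta,S\beta\rangle-\zeta(e)-\tfrac12\langle\zeta,(Q-I)\zeta\rangle-\tfrac12\|\Pi\zeta-\Pi e\|^2-\big(\zeta(Qg)+\langle g,e\rangle\big)^2\Big),$$
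where $e=B^*S\beta$.

This Gaussian expectation is bounded, and is uniformly continuous in $e$ on bounded sets. If $\Pi e=0$, the shift $\zeta\mapsto\zeta-(Q+\Pi)^{-1}e$ shows that it equals
$$e^{-N(F_N-G_N)(p)}(\det\widehat Q)^{-1/2}=\frac{e^{-N(F_N-G_N)(p)}}{\sqrt{(2\sigma-1)\,|\det(Q+\Pi)|}}.$$

*Step 3: the term $\Pi e$ is negligible.* We have $\nabla G_N=Sb_N$ on $\Sigma$, so $\|\Pi e\|^2=N|\nabla_\Sigma G_N|^2$. Moreover $G_N$ converges to a constant in $C^2(\Sigma)$. Integration by parts gives
$$\int_\Sigma\|\Pi e\|^2e^{-NG_N}d\mathrm{vol}=\int_\Sigma(\Delta_\Sigma G_N)\,e^{-NG_N}d\mathrm{vol}=o(1)\int_\Sigma e^{-NG_N}d\mathrm{vol}.$$
Since $N(F_N-G_N)$ is bounded, the proposition follows. ∎

## 7. Sharp energy bounds

**Proposition 11.** *Assume (H1) and (H4).*

*(a) Let $\mathcal C$ be closed and disjoint from $K_0$, and let $\varepsilon>0$. There are Lipschitz functions $f_N:M^N\to[0,1]$, equal to $0$ on $\mathcal C$ and to $1$ on a fixed neighbourhood of $\Sigma_0$, such that $\mathcal E(f_N)\le(1+\varepsilon)\mathrm{Cap}_N$ for large $N$.*

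*(b) Let $u_N$ be as in Lemma 8 with $h'=h$. Suppose that $c_N(\mathcal W')=c_N'+o(1)$ for every adjacent well $\mathcal W'$, with the same numbers $c_N'$. Then*
$$\mathcal E(u_N)\ge\big((c_N(\mathcal W)-c_N')^2-o(1)\big)\,\mathrm{Cap}_N .$$

*Proof.* Extend $\lambda$ to a continuous function on $\mathcal P$, bounded above and away from zero. Fix a small $\varepsilon$. By Lemmas 6 and 7, we can cover $\Sigma_1$ by bounded open sets $O_1,\dots,O_n$, with a field $v_j$ oriented on each $O_j$, such that for $\nu\in O_j$,
$$|\Xi'_{v_j}(\nu)+1|<\varepsilon,\qquad\nu(|v_j|^2)<\frac{1+\varepsilon}{\lambda(\nu)},\qquad\Upsilon_{v_j}(\nu)<(1+\varepsilon)\lambda(\nu).\tag{13}$$
Choose Lipschitz functions $\eta_j\ge0$, with supports at positive distance from $O_j^c$, such that $\sum_j\eta_j\le1$ with equality near $\Sigma_1$. Let $\Phi$ be the standard normal distribution function.

**Part (a).** Put $\Xi=\sum_j\eta_j\Xi_{v_j}$ and $\xi=\sqrt N\,\Xi(L_N)$. By Lemma 6 and (10), $\langle g_{v_j},Qg_{v_l}\rangle\le-(1-\varepsilon)$ on overlaps. So $\sigma\ge1-\varepsilon$ in Proposition 10.

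Each $\Xi_{v_j}$ vanishes on $\Sigma_1$. Hence for small $r$, on $\Sigma_1^{3r}$,
$$|\nabla\xi|\le\sum_j\eta_j\Upsilon_{v_j}^{1/2}+\sum_j\mathrm{Lip}(\eta_j)\,|\Xi_{v_j}|\le(1+\varepsilon)\sqrt\lambda .$$
Take $r$ so small that $\Sigma_1^{3r}$ also avoids $\mathcal C\cup\Sigma_0$, and that $\sum_j\eta_j=1$ there. Choose Lipschitz functions $\eta,\vartheta:\mathcal P\to[0,1]$ such that:

- $\eta=1$ on $\Sigma_1^r$, and $\eta=0$ outside $\Sigma_1^{2r}$;
- $\vartheta=1$ near $K_0\setminus\Sigma_1^r$, and $\vartheta=0$ near $(K_1\setminus\Sigma_1^r)\cup\mathcal C$.

Set
$$f_N=\eta\,\Phi(\xi)+(1-\eta)\vartheta .$$

By Lemma 6, every point of $\{F\le h\}\setminus\Sigma_1^r$ has a neighbourhood on which $\vartheta$ is constant, and on which either $\eta=0$ or $\vartheta=\mathbf 1_{\xi>0}$. We also have $|\Phi(\xi)-\mathbf 1_{\xi>0}|\le e^{-\xi^2/2}$ and $|\nabla\eta|=O(N^{-1/2})$. So on a fixed neighbourhood of $\{F\le h\}$, for large $N$,
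$$|\nabla f_N|^2\le(1+3\varepsilon)\frac\lambda{2\pi}\,e^{-\xi^2}\,\mathbf 1_{\Sigma_1^{2r}} .$$
Elsewhere $|\nabla f_N|$ is bounded, and by (F1) that region has mass at most $e^{-N(h+c)}$. Proposition 10 gives $\mathcal E(f_N)\le(1+C\varepsilon)\mathrm{Cap}_N$ with an absolute constant $C$.

**Part (b).** Fix $j$, and write $v=v_j$, $\xi=\xi_v$, and $T_t$ for the flow of $v$. Put $\tilde\eta_j=(\eta_j-\varepsilon/n)_+$. Choose $\delta$, no larger than in Lemma 6, such that
$$T_t\nu\in O_j\quad\text{and}\quad\eta_j(T_t\nu)\ge\tilde\eta_j(\nu)\qquad\text{for }\nu\in\operatorname{supp}\eta_j,\ |t|\le2\delta.$$
Let $\Omega=\{x:\eta_j(L_N(x))>0\}$. For every configuration $y$,
$$(1-\varepsilon)\sqrt N\int_{-\delta}^\delta\mathbf 1_\Omega(T_{-t}y)\,\Phi'(\xi(T_{-t}y))\,dt\le1.\tag{14}$$
Indeed, unless the integrand vanishes identically, the whole orbit segment lies in $O_j$. Then $t\mapsto\xi(T_{-t}y)$ has derivative at least $(1-\varepsilon)\sqrt N$.

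Put $\mathsf H(t,x)=H_N(T_tx)-\log\operatorname{Jac}T_t(x)$. Multiply (14) by $\eta_j|\nabla u_N|^2e^{-H_N}$, integrate in $y$, and substitute $y=T_tx$. This gives
$$\int\eta_j|\nabla u_N|^2e^{-H_N}\ge(1-\varepsilon)\sqrt N\int_\Omega\tilde\eta_j\,\Phi'(\xi)\int_{-\delta}^\delta|\nabla u_N|^2(T_tx)\,e^{-\mathsf H(t,x)}dt\,dx .\tag{15}$$

For $x\in\Omega$, (7) and (13) give $\mathsf H(t,x)\le H_N(x)+\sqrt N\,t\,\xi(x)-(1-\varepsilon)Nt^2/2$. Therefore
$$\int_{-\delta}^\delta e^{\mathsf H(t,x)}dt\le\sqrt{\frac{2\pi}{(1-\varepsilon)N}}\,\exp\Big(H_N(x)+\frac{\xi(x)^2}{2(1-\varepsilon)}\Big).$$
After decreasing $\delta$ and restricting $\Omega$ to a small neighbourhood of $\Sigma_1$, (13) also bounds the squared speed of $T_tx$ by $(1+2\varepsilon)N/\lambda(L_N(x))$. Put $d_N(x)=u_N(T_\delta x)-u_N(T_{-\delta}x)$. By Cauchy–Schwarz,
$$d_N(x)^2\le\frac{(1+2\varepsilon)N}\lambda\int_{-\delta}^\delta|\nabla u_N|^2(T_tx)\,e^{-\mathsf H}dt\int_{-\delta}^\delta e^{\mathsf H}dt .$$
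Inserting the last two estimates in (15), we obtain for small $r$
$$\int\eta_j|\nabla u_N|^2e^{-H_N}\ge(1-C\varepsilon)\int_{\Sigma_1^r}\tilde\eta_j\,\frac\lambda{2\pi}\,d_N^2\,e^{-H_N-\xi^2/(1-\varepsilon)}dx .\tag{16}$$

Now let $\Sigma_1\ni p_N\to p\in\operatorname{supp}\eta_j$. Under $\mathbb P_{p_N}$, the configurations $T_{\pm\delta}x$ have product laws, with regular kernels $T_{\pm\delta}\mu_{p_N}\Rightarrow T_{\pm\delta}\mu_p$. By Lemma 6, one of these limits lies in $\mathcal W$ and the other lies in an adjacent well. Lemma 8 shows that $d_N^2-(c_N(\mathcal W)-c_N')^2\to0$ in probability.

Apply Proposition 10 to (16), where $\sigma=1+O(\varepsilon)$. Sum over $j$, using $\sum_j\tilde\eta_j\ge1-\varepsilon$ on $\Sigma_1$, and let $\varepsilon\to0$. ∎

## 8. Proofs of the theorems

Let $O\subset\mathcal P$ be open and $s>0$. By [FOT, Lemmas 2.1.1 and 4.2.1], the function $u(x)=\mathbf E_xe^{-s\tau_O}$ minimises
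$$\mathcal E(u)+s\int_{O^c}u^2e^{-H_N}dx\tag{17}$$
among functions equal to $1$ on $O$.

We will repeatedly use the following compactness principle. Let $\mathcal C$ be compact, and suppose that $g_N(x^N)\to0$ whenever $x^N$ converges, along any subsequence, to a point of $\mathcal C$. Then
$$\lim_{r\to0}\limsup_N\ \sup\{|g_N(x)|:\mathrm{dist}(L_N(x),\mathcal C)\le r\}=0.\tag{18}$$

**Lemma 12.** *Let $q$ be critical, and let $\mathbb P_q(\Omega_N)$ be exponentially small. Then there is $T$ such that $\mathbf P_{x^N}(X_T\in\Omega_N)\to0$ whenever $x^N\to q$.*

*Proof.* Suppose that $\mathbb P_q(\Omega_N)\le e^{-cN}$. Let $\mathbf P^0$ be the law of independent particles in the potentials $V_q(a_i,\cdot)$.

Each one-particle semigroup has Bakry–Émery curvature bounded below. Wang's Harnack inequality [Wa] therefore gives $(P_1f(x))^2\le e^{C\,\mathrm{dist}(x,y)^2}P_1f^2(y)$. Integrate in $y$ over a unit ball and then use (F2). The transition density with respect to $\mu_{q,a}$ satisfies
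$$\|p_T(x,\cdot)\|^2_{L^2(\mu_{q,a})}\le1+e^{-c'T+C(1+|x|^2)},$$
where $|x|$ is the distance to a fixed point.

The average over particles of the logarithm of this bound converges as $N\to\infty$, because $L_N(x^N)$ converges in $\mathcal P$. By dominated convergence, the limit is less than $c/2$ for large $T$. Cauchy–Schwarz then gives $\mathbf P^0_{x^N}(X_T\in\Omega_N)\le e^{-cN/4}$.

As long as $|m(L_N)-q|\le\delta$, the drifts of $\mathbf P$ and $\mathbf P^0$ differ by at most $C\delta\sqrt N$. By Girsanov's theorem and Cauchy–Schwarz,
$$\mathbf P_{x^N}(X_T\in\Omega_N)\le e^{CNT\delta^2-cN/8}+\mathbf P_{x^N}\Big(\sup_{t\le T}|m(L_N(X_t))-q|>\delta\Big).$$
Choose $\delta$ small and apply (F3). ∎

Put $\mathcal C=\{F\le F_0\}\setminus\mathcal W$. By Lemma 5 this set is compact and disjoint from $K_0$.

**Lemma 13.** *Assume (H3), and let $t_N=e^{ND+o(N)}$.*

*(a) If $x^N\to\nu\in\mathcal C$, then $\tau_{\mathcal U}/t_N\to0$ in probability.*

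*(b) For all $r,\varepsilon>0$, $\ \sup_x\mathbf P_x(\tau_{\mathcal U\cup\Sigma_0^r}>\varepsilon t_N)\to0$.*

*Proof.* For (a), put $O=\mathcal U$ and $\mathcal Y=\mathcal C$. For (b), put $O=\mathcal U\cup\Sigma_0^r$ and $\mathcal Y=\{F<\infty\}$. Call $\nu$ *fast* if $\tau_O/t_N\to0$ in probability whenever $x^N\to\nu$.

Let $e=D-\gamma$ and $\mathcal Y_k=\mathcal Y\cap\{F\le\min F+(k-1)e\}$. These sets are compact and invariant under the McKean–Vlasov flow, and $\mathcal Y_0$ is empty. We show by induction on $k$ that all their points are fast.

Let $q\in\mathcal Y_k$ be critical. Its well at level $F(q)+\gamma$ contains a local minimiser with value at most $F(q)$. By (H3), this well meets $\Sigma_0\cup\mathcal U$. In case (a) it is disjoint from $\mathcal W$. So in both cases it meets $O$.

For $\rho>0$, put $O'=O\cup\mathcal Y_{k-1}^\rho$ and $u_N(x)=\mathbf E_xe^{-\tau_{O'}/t_N}$. Note that $\{F\le F(q)-e\}\subset\mathcal Y_{k-1}$. Comparing $u_N$ with the constant $1$ in (17) and using (F1), we get
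$$\mathcal E(u_N)\le t_N^{-1}e^{-N(F(q)-e)+o(N)}=e^{-N(F(q)+\gamma)+o(N)} .$$
By Lemma 8, $\mathbb P_q(u_N<1-\varepsilon)$ is exponentially small for every $\varepsilon>0$. Since $u_N(x)\ge e^{-T/t_N}\mathbf E_xu_N(X_T)$, Lemma 12 gives $u_N(x^N)\to1$ whenever $x^N\to q$.

Thus $\tau_{O'}/t_N\to0$ in probability. Apply the strong Markov property at $\tau_{O'}$, use (18) on $\mathcal Y_{k-1}$, and let $\rho\to0$. This shows that $q$ is fast.

From any other $\nu\in\mathcal Y_k$, the flow accumulates at a critical point of $\mathcal Y_k$. So $\nu$ is fast, by (F3) and (18). This completes the induction and proves (a).

In case (b), (F3) and (F4) now show that every $\nu$ with label marginal $\alpha$ is fast. By (F5), $L_N(X_1)$ is tight in $\mathcal P$, uniformly in $N$ and in the starting point. This gives the uniformity in $x$. ∎

### Proof of Theorem 1

Let $O=\mathcal U\cup\mathcal C^r$, with $r$ so small that $\overline O\cap K_0=\emptyset$. By (F1) and Proposition 10, the mass of $O^c$ under $e^{-H_N}dx$ is $(1+o(1))Z_N(\Sigma_0)$. This mass concentrates in every neighbourhood of $\Sigma_0$.

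Fix $s>0$, and let $u_N(x)=\mathbf E_xe^{-s\tau_O/\theta_N}$. Let $\mathcal J_N$ be the minimum of (17), with $s/\theta_N$ in place of $s$. Testing with $1-\frac s{1+s}f_N$, where $f_N$ comes from Proposition 11(a) for the set $\overline O$, gives
$$\mathcal J_N\le\Big(\frac s{1+s}+o(1)\Big)\mathrm{Cap}_N .$$

In particular, Lemma 8 applies to $u_N$ at level $h$. By (H2), the constants on the adjacent wells tend to $1$. Put $c_N=c_N(\mathcal W)$. Proposition 11(b) and (11) give
$$\frac{\mathcal J_N}{\mathrm{Cap}_N}\ge(1-c_N)^2+sc_N^2-o(1)=\frac s{1+s}+(1+s)\Big(c_N-\frac1{1+s}\Big)^2-o(1).$$
Hence $c_N\to1/(1+s)$.

Let $x^N\to q$, where $q\in\mathcal W$ is critical. By (F3), $u_N(x^N)=\mathbf E_{x^N}u_N(X_T)+o(1)$ for each $T$. Lemmas 8 and 12 then give $u_N(x^N)\to1/(1+s)$.

From any $\nu\in\mathcal W$, the flow stays in $\mathcal W$ and accumulates at such a point $q$. By (F3) and (18), the same limit holds when $x^N\to\nu$. As $s$ was arbitrary, $\tau_O/\theta_N$ is asymptotically exponential with mean one.

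We have $\tau_O\le\tau_{\mathcal U}$. Lemma 13(a) and (18) give
$$\lim_{r\to0}\limsup_N\mathbf P_{x^N}(\tau_{\mathcal U}-\tau_O>\varepsilon\theta_N)=0 .$$
This proves convergence in law for $\nu\in\mathcal W$. The more general initial conditions follow from (F3) and the Markov property.

Finally, Lemma 13(b), together with (18) on $\Sigma_0$, gives $\limsup_N\sup_x\mathbf P_x(\tau_{\mathcal U}>\theta_N)\le e^{-1}$. Iterating with the Markov property, we obtain for $0<s<1$
$$\limsup_N\sup_x\mathbf E_xe^{s\tau_{\mathcal U}/\theta_N}\le C_s:=\sum_{k\ge0}e^{s(k+1)-k}.\tag{19}$$
So all moments converge. ∎

### Proof of Theorem 2

Write $Z_0=Z_N(\Sigma_0)$ and $Z_*=Z_N(\Sigma_*)$. Small neighbourhoods of these manifolds have masses $(1+o(1))Z_0$ and $(1+o(1))Z_*$. Take $f_N$ from Proposition 11(a), vanishing near $\Sigma_*$. Its Rayleigh quotient gives
$$\mathrm{gap}_N\le(1+o(1))\,\mathrm{Cap}_N\,(Z_0^{-1}+Z_*^{-1})=e^{-ND+o(N)} .$$

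For the lower bound, let $u_N$ be an eigenfunction for $\mathrm{gap}_N$ with $\|u_N\|_\infty=1$. It has mean zero, and $\mathcal E(u_N)\le e^{-N(F_*+D)+o(N)}$. Let $c_N^*$ be its constant on the well of $\Sigma_*$ at level $F_*+D$. Since $u_N(x)=e^{T\,\mathrm{gap}_N}\mathbf E_xu_N(X_T)$, Lemmas 8 and 12 show that (18) holds for $u_N-c_N^*$ on $\Sigma_*$.

*Case $F_*<F_0$.* The Gibbs measure concentrates near $\Sigma_*$, so $c_N^*\to0$ by (11). Suppose that $\mathrm{gap}_N\,\theta_N\le s<1$ along a subsequence. Stop the martingale $e^{t\,\mathrm{gap}_N}u_N(X_t)$ at $\tau_{\Sigma_*^r}$. By (19),
$$1\le C_s\limsup_N\ \sup\{|u_N(x)|:\mathrm{dist}(L_N(x),\Sigma_*)\le r\}.$$
The right side tends to zero as $r\to0$, a contradiction. Since $Z_0/Z_*\to0$, this proves the theorem in this case.

*Case $F_*=F_0$.* Now $F_*+D=h$, and by (H2) the only adjacent well is the well of $\Sigma_*$. Put $c_N=c_N(\mathcal W)$. As above, (18) holds for $u_N-c_N$ on $\Sigma_0$.

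Let $\tau'$ be the hitting time of $(\Sigma_0\cup\Sigma_*)^r$. Lemma 13(b) and the Markov property give $\sup_x\mathbf E_xe^{\tau'\mathrm{gap}_N}\to1$. By optional stopping, $\max(|c_N|,|c_N^*|)\to1$.

Because $u_N$ has mean zero, $Z_0c_N+Z_*c_N^*=o(Z_0+Z_*)$. Hence $\liminf|c_N-c_N^*|\ge1$. By (11), (F1) and $Z_0/Z_*=e^{o(N)}$,
$$\int u_N^2e^{-H_N}=\min_{b\in\mathbb R}\int(u_N-b)^2e^{-H_N}\le\frac{Z_0Z_*}{Z_0+Z_*}\big((c_N-c_N^*)^2+o(1)\big).$$
Dividing the bound of Proposition 11(b) by this estimate finishes the proof. ∎

## 9. Proofs of the corollaries

### Proof of Corollary 3

*Genericity.* Let $\bar m(y)$ be the $\alpha$-average of the mean of $\phi$ under the law proportional to $e^{-V-\langle y,\phi\rangle}dx$. Critical points for the perturbed potential correspond, through $y=k+Sp$, to solutions of $y-S\bar m(y)=k$. The left side is a smooth Fredholm map of index zero. Its derivative $I+SBB^*$ is invertible exactly when $Q$ is. The Sard–Smale theorem gives the first claim.

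*The well and its gate.* Let $F$ be Morse. Since $|m(\mu_p)|=o(|p|)$ as $|p|\to\infty$, the critical set is bounded in $\mathcal H$. So $F=G$ is bounded on it, and it is compact by (F1). By the inverse function theorem it is finite.

Thus $p_0$ is a strict local minimiser, and $h>F(p_0)$ by compactness of sublevel sets. By (6), any two points of $\mathcal W$ are joined by a polygonal path on which $\sup F<h$. The definition of $h$ therefore gives $\Sigma_0=\{p_0\}$. No local minimiser lies in $K_0\setminus\mathcal W$, since points of this set have $F=h$ and are limits of points with $F<h$.

Suppose that the gate were empty. Then for small $\varepsilon$, the set $\{F\le h+\varepsilon\}$ would lie in disjoint neighbourhoods of $K_0$ and $K_1$. This contradicts the definition of $h$.

*Gate points have index at least one.* Suppose that $Q_p>0$, and put $\Gamma=BB^*$. For small $s$ we have $(\Gamma+s)^{-1}+S\ge s$. Let $y=m(\nu)-p$ be small. Apply the entropy inequality, label by label, to the function $\langle(\Gamma+s)^{-1}y,\phi\rangle$. This gives
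$$\mathrm{Ent}(\nu|\mu_p)\ge\tfrac12\langle y,(\Gamma+s)^{-1}y\rangle-O(|y|^3).$$
By (5), $p$ is a local minimiser, so it is not in the gate.

*Gate points have index at most one.* Otherwise $-Q_p$ would be a scalar product on a plane of functions $g_v$. Take three lines in this plane at mutual angles $\pi/3$, and an oriented field on each. By Lemma 6, the three pairwise scalar products are nonnegative. But their product is negative for every choice of signs. This proves (H1).

Every well contains a local minimiser, which gives (H2). For (H3), take $\gamma<D$ larger than $h-F(q)$ for each of the finitely many local minimisers $q\in\mathcal W\setminus\{p_0\}$. If there are exactly two local minimisers, $\Sigma_*$ consists of the second one. ∎

### Proof of Corollary 4

By the GHS inequality [EMN], the odd function $\mathsf m$ is concave on $[0,\infty)$. It is also analytic, increasing and sublinear, so the concavity is strict. In particular $0<\mathsf m'\le\chi_0$.

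The magnetisation profile $u$ of a critical point solves $u=\mathsf m(J*u)$. Each partial derivative $\partial u$ has mean zero and satisfies
$$\chi_0^{-1}\|\partial u\|^2\le\int\frac{(\partial u)^2}{\mathsf m'(J*u)}=\langle\partial u,J*\partial u\rangle .$$
The assumption on $\hat J$ forces $\partial u=0$. So the critical points are the three constant profiles $0$ and $\pm u_*$.

At these points, the eigenvalues of $Q$ other than $1$ are $1-\chi\hat J(k)$, with $\chi=\chi_0$ or $\chi=\chi_*$. Strict concavity gives $\chi_*\hat J(0)<1$. Hence $F$ is Morse, with two minima and one saddle of index one.

Riemann sums of smooth periodic functions converge faster than any power of $N$. So (H4) holds, and $N(F_N-F)\to0$ at the three critical points.

For $g$ independent of the label, the equation $(Q+\lambda A^{-1})g=0$ at the saddle reads $(1+\lambda A^{-1})g=\hat J(0)\langle x,g\rangle x$. It has a nonzero solution exactly when (3) holds. Equation (3) has a positive root, because its left side decreases from $\chi_0\hat J(0)>1$ to $0$. Corollary 3 and Theorems 1 and 2 now give the result. ∎
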